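\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cdr}{\mathcal{C}_\ell}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{P\'{o}lya's conjecture for cylinders over star-shaped domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove P\'{o}lya's conjecture for the Dirichlet eigenvalues of cylinders of any height over any star-shaped base in $\R^n$, $n\geq3$, with no regularity assumption. This follows from the main result: on star-shaped domains, Berezin's inequality holds with the semiclassical constant, and with a negative remainder, for Riesz means of order $1/2$. In particular, the critical Riesz exponent for convex domains is at most $1/2$. The conjecture also follows for cylinders whose base is the region under a graph, and for all bounded domains which tile one of the corresponding infinite cylinders.
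\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ be an open set of finite measure, with Dirichlet eigenvalues $\lambda_1(\Omega)\leq\lambda_2(\Omega)\leq\dots$ and counting function $\cN_\Omega(\lambda)=\#\{k:\lambda_k(\Omega)\leq\lambda\}$. P\'{o}lya's conjecture says that the leading term in Weyl's law is a bound at all energies, that is,
\begin{equation}\label{polya}
\lambda_k(\Omega)\geq 4\pi^2\left(\frac{k}{\omega_n|\Omega|}\right)^{2/n}\qquad\text{for all }k,
\end{equation}
where $\omega_n$ is the volume of the unit ball. P\'{o}lya proved it for tiling domains~\cite{P}. It is the case $\gamma=0$ of the family of inequalities
\begin{equation}\label{riesz}
\sum_k\bigl(\lambda-\lambda_k(\Omega)\bigr)_+^{\gamma}\leq L_{\gamma,n}|\Omega|\,\lambda^{\gamma+n/2},
\qquad L_{\gamma,n}=\frac{\Gamma(\gamma+1)}{(4\pi)^{n/2}\,\Gamma(\gamma+1+n/2)},
\end{equation}
each of which implies those with larger $\gamma$~\cite{AL}. Berezin~\cite{B} and Li and Yau~\cite{LY} established~\eqref{riesz} for $\gamma\geq1$. This gives~\eqref{polya} up to a factor $n/(n+2)$; see~\cite{S,WX} for recent improvements of that factor.

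One line of work has been to enlarge the list of domains for which~\eqref{polya} is known. Filonov, Levitin, Polterovich and Sher added balls and annuli~\cite{FLPS1,FLPS2}, and Jiang and Lin added certain domains with holes~\cite{JL}. In a recent preprint, Tang and Wang obtained all bounded simply connected planar domains~\cite{TW}. No result of comparable generality is available in higher dimensions.

A second line concerns products. Laptev~\cite{L} deduced from Berezin's inequality that $\Omega\times\Omega'$ satisfies the conjecture whenever $\Omega'$ does and has dimension at least two. This leaves out the simplest products, namely the cylinders $\cdr=\Omega\times(0,\ell)$. Freitas and Salavessa~\cite{FS} drew attention to this open case and settled it for sufficiently small $\ell$, under a non-periodicity condition on the billiard in $\Omega$. He and Wang~\cite{HW} treated more general thin products, and Guo, Miao, Wang and Zhan~\cite{GMWZ} gave refined bounds for cylinders whose base is assumed to satisfy the conjecture.

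The difficulty with long cylinders is that the conjecture for all $\ell$ is equivalent to~\eqref{riesz} for the base with $\gamma=1/2$. The function $t\mapsto(\lambda-t)_+^{\gamma}$ is convex only for $\gamma\geq1$, and Berezin's argument depends on this convexity. Frank and Larson~\cite{FL1,FL2} showed that, for convex domains, inequality~\eqref{riesz} persists down to a critical exponent which is smaller than one. Their result gives no explicit value for it.

In this paper we reach the exponent $1/2$ for all star-shaped domains. For such a domain $\Omega\subset\R^n$, $n\geq3$, we prove that
\begin{equation}\label{half}
\sum_k\bigl(\lambda-\lambda_k(\Omega)\bigr)_+^{1/2}\leq L_{1/2,n}|\Omega|\,\lambda^{(n+1)/2}\qquad\text{for all }\lambda>0.
\end{equation}
Theorem~\ref{main} gives this with a remainder term. Hence \emph{every cylinder over $\Omega$ satisfies P\'{o}lya's conjecture} (Theorem~\ref{cyl}), although the conjecture is not known for $\Omega$ itself. As planar bases are covered by~\cite{TW}, this settles the case of bounded convex cylinders in all dimensions. We do not settle the case of an arbitrary base, and we do not consider Neumann eigenvalues.

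The idea is to read the eigenvalue problem as a system of ordinary differential equations in the radius, with one component for each ray. When the radius decreases in a star-shaped domain, rays enter the domain and never leave it. An energy of Rellich type is then monotone. This bounds the characteristic determinant of the system on the imaginary axis, and a trace formula turns that bound into an estimate for the Riesz mean. For $n\geq6$ the resulting quantity lies below the Weyl term. In lower dimensions the curvature of the spheres produces an excess. We remove it by letting the potential depend analytically on the spectral parameter, which converts the loss of energy along the rays into a gain of the order of a boundary term.

The next section contains the one-dimensional lemma. In Section~\ref{star} we apply it to star-shaped domains, and in Section~\ref{examples} we derive P\'{o}lya's inequality for cylinders and related domains.

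\section{The basic lemma}

We write $\ind q$ for the largest dimension of a subspace on which a quadratic form $q$ is negative definite. Given numbers $\rho_1,\dots,\rho_N$ in an interval $(r_0,R)$, let
\[
\mathcal V=\bigl\{v\in H^1((r_0,R);\C^N):\ v_\alpha=0\text{ on }[\rho_\alpha,R),\ \alpha=1,\dots,N\bigr\}.
\]

\begin{lemma}\label{basic}
Let $A(r)$, $r_0\leq r\leq R$, be real symmetric $N\times N$ matrices such that $A'$ is Lipschitz and
\begin{equation}\label{hyp}
A(r_0)\geq0,\qquad A'\geq0,\qquad A''\geq-\tfrac32A'.
\end{equation}
Let $\beta\geq0$, and let $\Theta$ be a real symmetric matrix with $0\leq\Theta\leq A(r_0)$. For $y>0$ and $v\in\mathcal V$ set
\begin{multline}\label{form}
q_y[v]=\int_{r_0}^R\Bigl(|v'|^2+y^2|v|^2-\bigl\langle v,(A+\tfrac16A')v\bigr\rangle\Bigr)dr\\
+y|v(r_0)|^2-\frac{\beta}{y+1/2}\langle v(r_0),\Theta v(r_0)\rangle.
\end{multline}
Then
\[
\int_0^1\ind q_y\,dy\leq\sum_{\alpha=1}^N\left[\frac{\beta^2}{2}\,\Theta_{\alpha\alpha}
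+\int_{r_0}^{\rho_\alpha}\Bigl(\frac{A_{\alpha\alpha}}{4}+\frac{A'_{\alpha\alpha}}{60}\Bigr)dr\right].
\]
\end{lemma}

\begin{proof}
Let $\tilde q_y$ be the form obtained from $q_y$ on replacing $A+\frac16A'$ by
\[
W_y=A+\frac{A'}{3(1+y)}.
\]
Since $A'\geq0$, we have $\tilde q_y\leq q_y$ for $y\leq1$. It therefore suffices to bound $\int_0^\infty\ind\tilde q_y\,dy$.

\smallskip
\emph{The determinant.} Let $P(r)$ be the diagonal projection onto the coordinates $\alpha$ with $\rho_\alpha>r$. For $\re y>-1/2$, let the $N\times N$ matrices $U$ and $G$ solve the Volterra system
\begin{equation}\label{volterra}
U(r)=\int_r^Re^{-2y(t-r)}G(t)\,dt,\qquad G(r)=P(r)-\int_r^RP(t)W_y(t)U(t)\,dt.
\end{equation}
They are analytic in $y$. Since $P$ is non-increasing, $U=PUP$ and $G=PGP$. Away from the points $\rho_\alpha$ we have
\begin{equation}\label{ode}
U'=2yU-G,\qquad G'=PW_yU.
\end{equation}
Define
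\[
D(y)=\det\Bigl(G(r_0)-\frac{\beta}{y+1/2}\,\Theta U(r_0)\Bigr).
\]

For $y>0$ and $\xi\in\C^N$, the function $v=e^{-yr}U\xi$ belongs to $\mathcal V$ and satisfies
\begin{equation}\label{system}
-v_\alpha''+y^2v_\alpha=(W_yv)_\alpha\quad\text{on }(r_0,\rho_\alpha),\qquad\alpha=1,\dots,N.
\end{equation}
Moreover $yv-v'=e^{-yr}G\xi$, so that $v_\alpha'(\rho_\alpha-)=-e^{-y\rho_\alpha}\xi_\alpha$. A solution of~\eqref{system} in $\mathcal V$ is determined by these $N$ slopes, and so all solutions are of this form. The null vectors of $\tilde q_y$ are the solutions for which $yv-v'=\beta(y+1/2)^{-1}\Theta v$ at $r_0$. Hence the nullity of $\tilde q_y$ does not exceed the order of vanishing of $D$ at $y$. The eigenvalues of $\tilde q_y$ depend continuously on $y$, and they are all positive for large $y$. Thus $\ind\tilde q_y$ is at most the number of zeros of $D$ in $(y,\infty)$. If $z_j$ denote the zeros of $D$ in the open right half-plane, repeated according to multiplicity, it follows that
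\begin{equation}\label{zeros}
\int_0^\infty\ind\tilde q_y\,dy\leq\sum_j\re z_j.
\end{equation}

\smallskip
\emph{The trace formula.} By Gronwall's inequality, $U$, $G$ and $(G-P)'$ are bounded uniformly in $\re y\geq0$. Write $G=P+(G-P)$ in the first equation of~\eqref{volterra} and integrate the second term by parts. This gives
\[
U(r)=U_0(r)+\frac1{2y}\Bigl((G-P)(r)+\int_r^Re^{-2y(t-r)}(G-P)'(t)\,dt\Bigr),
\]
where $U_0$ is diagonal with entries $(1-e^{-2y(\rho_\alpha-r)_+})/(2y)$. Hence $U=O(|y|^{-1})$. The second equation of~\eqref{volterra} now shows that $G-P$ and $(G-P)'$ are $O(|y|^{-1})$, and therefore $U=U_0+O(|y|^{-2})$. Since $P(r_0)=I$ and $W_y=A+O(|y|^{-1})$, we obtain
\begin{equation}\label{asymp}
D(y)=1-\frac cy+O(|y|^{-2}),\qquad c=\frac12\sum_\alpha\int_{r_0}^{\rho_\alpha}A_{\alpha\alpha}\,dr,
\end{equation}
uniformly as $|y|\to\infty$ in $\re y\geq0$. In particular, $D$ has finitely many zeros in the closed half-plane, and the Poisson--Jensen formula reads
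\[
\log|D(y)|=\sum_j\log\left|\frac{y-z_j}{y+\bar z_j}\right|+\frac y\pi\int_{\R}\frac{\log|D(iw)|}{y^2+w^2}\,dw,\qquad y>0.
\]
By~\eqref{asymp}, the even function $\log|D(iw)|$ is integrable. Multiplying by $y$ and letting $y\to\infty$, we find
\begin{equation}\label{trace}
\sum_j\re z_j=\frac c2+\frac1{2\pi}\int_0^\infty\log|D(iw)|^2\,dw.
\end{equation}

\smallskip
\emph{The energy.} Let $y=iw$ with $w>0$. Then $W_y=\Lambda-i\tau A'$, where
\[
\Lambda=A+\frac{A'}{3(1+w^2)},\qquad\tau=\frac{w}{3(1+w^2)}.
\]
By~\eqref{hyp} we have $\Lambda\geq A\geq0$ and $\Lambda'\geq\kappa A'$, with $\kappa=(w^2+\frac12)/(w^2+1)$. For $\varepsilon>0$, consider the positive definite matrix
\[
E=G^*G+U^*\Lambda U+(I-P)+\varepsilon I.
\]
As $G=PGP$, the jumps of $G^*G$ cancel those of $I-P$. Hence $E$ is Lipschitz in $r$, and $E(R)=(1+\varepsilon)I$. From~\eqref{ode} and $\re y=0$ we get
\[
E'=U^*\Lambda'U-i\tau\,G^*A'U+i\tau\,U^*A'G\geq-\frac{\tau^2}{\kappa}\,G^*A'G,
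\]
where we used $\Lambda'\geq\kappa A'\geq0$ and completed the square. Since $E\geq G^*G$ and $G=PG$, we also have $GE^{-1}G^*\leq P$. Therefore
\[
(\log\det E)'=\tr(E^{-1}E')\geq-\frac{\tau^2}{\kappa}\tr(PA').
\]

Now $D(iw)=\det(XZ)$, where
\[
X=\Bigl(I,\ -\frac{\beta\,\Theta^{1/2}}{iw+1/2}\Bigr),\qquad
Z=\begin{pmatrix}G(r_0)\\ \Theta^{1/2}U(r_0)\end{pmatrix}.
\]
The Cauchy--Binet formula and the Cauchy--Schwarz inequality give $|D(iw)|^2\leq\det(XX^*)\det(Z^*Z)$. Furthermore $Z^*Z\leq E(r_0)$, because $\Theta\leq\Lambda(r_0)$. Letting $\varepsilon\to0$, we conclude that
\[
\log|D(iw)|^2\leq\frac{\beta^2\tr\Theta}{w^2+1/4}+\frac{\tau^2}{\kappa}\int_{r_0}^R\tr(PA')\,dr.
\]
Finally,
\[
\frac1{2\pi}\int_0^\infty\frac{dw}{w^2+1/4}=\frac12
\]
and
\[
\frac1{2\pi}\int_0^\infty\frac{\tau^2}{\kappa}\,dw
=\frac1{18\pi}\int_0^\infty\frac{w^2\,dw}{(w^2+1)(w^2+\frac12)}=\frac1{36(1+2^{-1/2})}<\frac1{60}.
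\]
The lemma follows from~\eqref{zeros} and~\eqref{trace}.
\end{proof}

\begin{remark}
In terms of the potential $W=A+\frac16A'$, the integrand in the lemma is the diagonal of $\frac14W-\frac1{40}A'$. Here $\frac14=L_{1/2,1}$ is the semiclassical constant, and the second term is the gain mentioned in the introduction. For general potentials on the line the sharp constant is $\frac12$~\cite{HLT}, and the inequality with $\frac14$ holds in the opposite direction~\cite{GGM,LW}.
\end{remark}

\begin{remark}
When $A$ is constant and $\beta=0$, the pair $(G,A^{1/2}U)$ solves a focusing Zakharov--Shabat system, and~\eqref{trace} is the first trace identity of~\cite{ZS}. The use of trace identities for matrix potentials to obtain sharp bounds in higher dimensions is due to Laptev and Weidl~\cite{LW}. Eigenvalue bounds which exploit the monotonicity of a potential go back to Calogero~\cite{C}.
\end{remark}

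\section{Riesz means of star-shaped domains}\label{star}

We call an open set $\Omega\subset\R^n$ star-shaped if $t\Omega\subset\Omega$ for all $0<t\leq1$.

\begin{thm}\label{main}
For every $n\geq3$ there exists $\varepsilon_n>0$ such that, for all star-shaped open sets $\Omega\subset\R^n$ of finite measure and all $\lambda>0$,
\[
\sum_k\bigl(\lambda-\lambda_k(\Omega)\bigr)_+^{1/2}\leq L_{1/2,n}\,\lambda^{(n+1)/2}
\left(|\Omega|-\varepsilon_n\int_\Omega\frac{dx}{1+\sqrt\lambda\,|x|}\right).
\]
In particular, inequality~\eqref{riesz} holds on $\Omega$ for all $\gamma\geq1/2$.
\end{thm}

The proof occupies the rest of this section. The last assertion follows from the first by integration in $\lambda$, as in~\cite{AL}. By scaling we may take $\lambda=1$.

Put $p=n-1$, and give $\Sp^p$ its normalised measure. Let $\Pi_l$ be the projection onto the spherical harmonics of degree $l$, and let $m_l$ be its rank. The kernel of $\Pi_l$ is real and bounded in modulus by $m_l$. Define
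\[
c_l=\sqrt{\bigl(l+\tfrac p2\bigr)\bigl(l+\tfrac p2-1\bigr)},\qquad
W_l(r)=\Bigl(1-\frac{c_l^2}{r^2}\Bigr)_+,\qquad\sigma(r)=\sum_{l\geq0}m_lW_l(r).
\]
We shall use the following parameters.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|cccc}
n&3&4&5&\geq6\\ \hline
r_0&2&5/2&3&p/2\\
\delta&3/4&7/10&2/3&0
\end{array}
\]

\subsection{The radial form}
We first replace the ball of radius $r_0$ by a boundary term.

\begin{lemma}\label{radial}
Let $u\in C_c^\infty(\R^n)$, and regard $v(r)=r^{p/2}u(r\,\cdot)$ as a function with values in $L^2(\Sp^p)$. For $0\leq y\leq1$ we have
\[
\int_{\R^n}\bigl(|\nabla u|^2+(y^2-1)|u|^2\bigr)dx\geq n\omega_n\,Q_y[v],
\]
where
\[
Q_y[v]=\int_{r_0}^\infty\Bigl(\|v'\|^2+y^2\|v\|^2-\sum_lW_l\|\Pi_lv\|^2\Bigr)dr
+y\|v(r_0)\|^2-\frac{\delta\,\|\Pi_0v(r_0)\|^2}{y+1/2}.
\]
\end{lemma}

\begin{proof}
By orthogonality we may assume that $u=r^lh(r)Y(\theta)$, where $Y$ is a normalised spherical harmonic of degree $l$. Put $k^2=1-y^2$ and $d=n+2l$. After division by $n\omega_n$, the exterior of the ball contributes
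\[
\int_{r_0}^\infty\Bigl(\|v'\|^2+\Bigl(y^2-1+\frac{c_l^2}{r^2}\Bigr)\|v\|^2\Bigr)dr+\frac p{2r_0}\|v(r_0)\|^2,
\]
and the interior contributes
\[
\int_0^{r_0}\bigl(|h'|^2-k^2|h|^2\bigr)r^{d-1}dr+\frac l{r_0}\|v(r_0)\|^2.
\]
Suppose that $\chi$ is a smooth positive function on $[0,r_0]$ such that
\begin{equation}\label{super}
\chi''+\frac{d-1}r\chi'+k^2\chi\leq0.
\end{equation}
Expanding $\int_0^{r_0}|h'-h\chi'/\chi|^2r^{d-1}dr\geq0$ shows that the interior integral is at least $(\chi'/\chi)(r_0)\|v(r_0)\|^2$. It thus remains to estimate
\[
b=\frac{l+p/2}{r_0}+\frac{\chi'(r_0)}{\chi(r_0)}.
\]

If $l+p/2\geq r_0$, then $d\geq2r_0$, and $\chi=\exp(-(1-y)r^2/(2r_0))$ satisfies~\eqref{super}. This gives $b\geq y$, as required.

The only other case is $l=0$ and $n\in\{3,4,5\}$. Here we take $\chi=(1-s)^2$ with $s=k^2r^2/(4n)$. The left-hand side of~\eqref{super} is then $k^2s(s-1+2/n)$, which is non-positive for $r\leq r_0$. We find $b=p/(2r_0)-k^2\vartheta_n$, where
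\[
\vartheta_3=\frac2{2+y^2},\qquad\vartheta_4=\frac{40}{39+25y^2},\qquad\vartheta_5=\frac{12}{11+9y^2}.
\]
Each $\vartheta_n$ is at most $1/(y+\frac12)$, because $(y-1)^2$, $25y^2-40y+19$ and $9y^2-12y+5$ are non-negative. Hence
\[
b\geq\frac p{2r_0}-\frac{1-y^2}{y+1/2}=y+\Bigl(\frac p{2r_0}-\frac12\Bigr)-\frac{3/4}{y+1/2}\geq y-\frac{\delta}{y+1/2},
\]
since the bracket equals $0$, $\frac1{10}$ and $\frac16$ for $n=3$, $4$ and $5$, respectively.
\end{proof}

\subsection{Reduction to a single ray}
For $r\geq r_0$, define $A_l$ by
\[
A_l+\tfrac16A_l'=W_l,\qquad A_l(r_0)=W_l(r_0)-\tfrac16W_l'(r_0).
\]
We check that each $A_l$ satisfies~\eqref{hyp}. The number $r_0-p/2$ is an integer. Hence either $c_l>r_0$ and $A_l(r_0)=0$, or $c_l^2\leq r_0(r_0-1)$. In the latter case $W_l(r_0)\geq1/r_0$ and $W_l'(r_0)\leq2/r_0$, so that $A_l(r_0)>0$. Next, $A_l'=6(W_l-A_l)$ is Lipschitz, and
\[
A_l'(r)=e^{-6(r-r_0)}W_l'(r_0)+6\int_{r_0}^re^{-6(r-t)}W_l'(t)\,dt\geq0.
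\]
Since $r^3W_l'$ is non-decreasing and $r_0\geq2$, we have $W_l'(t)\leq e^{3(r-t)/2}W_l'(r)$ for $r_0\leq t\leq r$. It follows that $A_l'\leq\frac43W_l'$, and so $A_l''=6(W_l'-A_l')\geq-\frac32A_l'$.

Set
\[
a(r)=\sum_lm_lA_l(r),\qquad B_0=\frac{\delta^2}{2A_0(r_0)},\qquad
B(\rho)=B_0+\int_{r_0}^\rho\Bigl(\frac a4+\frac{a'}{60}\Bigr)dr.
\]
The quantity $B(\rho)$ is the bound which Lemma~\ref{basic} assigns to a ray of length $\rho$. Since $L_{1/2,n}\,\omega_n=1/(n+1)!$, the corresponding part of the Weyl term is $\rho^n/(n+1)!$.

\begin{lemma}\label{ray}
For every $n\geq3$ there exists $\eta_n>0$ such that
\[
B(\rho)\leq\frac{\rho^n}{(n+1)!}-\eta_n\rho^{n-1}\qquad\text{for all }\rho\geq r_0.
\]
\end{lemma}

We prove this elementary inequality in the next subsection.

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{ray}, there exists $\varepsilon_n\in(0,1)$ such that, for $\rho\geq r_0$,
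\begin{equation}\label{BF}
B(\rho)\leq L_{1/2,n}\,n\omega_n\int_0^\rho\Bigl(1-\frac{\varepsilon_n}{1+r}\Bigr)r^{n-1}dr.
\end{equation}
Let $J$ be the number of eigenvalues of $\Omega$ below $1$, and fix $\epsilon>0$. Choose nested subspaces $\mathcal M_1\subset\dots\subset\mathcal M_J$ of $C_c^\infty(\Omega)$ such that $\dim\mathcal M_j=j$ and the Rayleigh quotient on $\mathcal M_j$ is at most $\lambda_j(\Omega)+\epsilon$.

All these functions are supported in one compact subset of $\Omega$, and $\Omega$ is open and star-shaped. Hence, for any partition of $\Sp^p$ into cells of positive measure and sufficiently small diameter, we may select cells $S_1,\dots,S_N$ and radii $\rho_\alpha>r_0$ with the following properties. The disjoint cones
\[
\{r\theta:\ \theta\in S_\alpha,\ 0<r<\rho_\alpha\}
\]
lie in $\Omega$, and they cover the part of the supports where $|x|\geq r_0$.

Let $\mathcal E$ be the operator of averaging over the cells of the partition, and let $u$ and $v$ be related as in Lemma~\ref{radial}. As the mesh tends to zero, $\mathcal Ev\to v$ in $H^1((r_0,\infty);L^2(\Sp^p))$, uniformly for $u$ in the unit sphere of $\mathcal M_J$. The forms $Q_y$ are bounded on this space, uniformly in $y\in[0,1]$. For a fine enough partition, Lemma~\ref{radial} therefore gives
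\begin{equation}\label{disc}
n\omega_n\,Q_y[\mathcal Ev]\leq\bigl(\lambda_j(\Omega)+2\epsilon+y^2-1\bigr)\|u\|^2,\qquad u\in\mathcal M_j,\quad0\leq y\leq1.
\end{equation}

Identify $\C^N$ with the span of the orthonormal functions $|S_\alpha|^{-1/2}\mathbf 1_{S_\alpha}$, and take $R>\max\rho_\alpha$. Then $\mathcal Ev\in\mathcal V$. The restriction of $Q_y$ to $\mathcal V$ is the form~\eqref{form}, where $A$ and $\Theta$ are the compressions to $\C^N$ of $\sum_lA_l\Pi_l$ and $A_0(r_0)\Pi_0$, and $\beta=\delta/A_0(r_0)$. The hypotheses of Lemma~\ref{basic} are preserved under compression. By~\eqref{disc}, $\ind q_y\geq j$ whenever $y^2<1-2\epsilon-\lambda_j(\Omega)$. Since $(\Pi_l)_{\alpha\alpha}\leq m_l|S_\alpha|$, Lemma~\ref{basic} and~\eqref{BF} yield
\[
\sum_j\bigl(1-2\epsilon-\lambda_j(\Omega)\bigr)_+^{1/2}\leq\int_0^1\ind q_y\,dy\leq\sum_\alpha|S_\alpha|B(\rho_\alpha)
\leq L_{1/2,n}\int_\Omega\Bigl(1-\frac{\varepsilon_n}{1+|x|}\Bigr)dx.
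\]
Letting $\epsilon\to0$ completes the proof.
\end{proof}

\subsection{Proof of Lemma~\ref{ray}}
Let
\[
T(\rho)=\frac14\int_{r_0}^\rho\sigma\,dr,\qquad Y(\rho)=\frac14\int_{r_0}^\rho a\,dr.
\]
From $a+a'/6=\sigma$ we get $T-Y=(a-a(r_0))/24\geq0$. Consequently
\begin{equation}\label{BTY}
B=B_0+\tfrac25T+\tfrac35Y\leq B_0+T,\qquad Y+\tfrac16Y'=T+\tfrac1{24}a(r_0).
\end{equation}
Suppose that $f$ is a polynomial with $f\geq T$ and $f'''\geq0$ on $[r_0,\infty)$, and that
\begin{equation}\label{K}
K\geq\max\Bigl\{\frac{a(r_0)}{24},\ \frac{f'(r_0)}6-\frac{f''(r_0)}{36}\Bigr\}.
\end{equation}
The function $\bar Y=f-f'/6+f''/36+K$ then satisfies $\bar Y(r_0)\geq0=Y(r_0)$ and
\[
\bar Y+\tfrac16\bar Y'=f+\tfrac1{216}f'''+K\geq Y+\tfrac16Y'.
\]
Hence $Y\leq\bar Y$, and
\begin{equation}\label{Bf}
B\leq B_0+\frac{3K}5+f-\frac{f'}{10}+\frac{f''}{60}.
\end{equation}
In dimensions three to five, only the degrees $l=0$ and $l=1$ contribute at $r_0$, and we find the following values.
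\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|ccc}
n&3&4&5\\ \hline
A_0(r_0)&1&108/125&61/81\\
a(r_0)&9/4&268/125&166/81\\
B_0&9/32&<0.284&<0.296
\end{array}
\]
For the polynomials chosen below in these three dimensions, the second entry in~\eqref{K} is less than $0.09$. We may therefore take $K=3/32$, so that $3K/5=0.05625$.

\smallskip
\emph{A pointwise bound.} We shall use the inequality
\begin{equation}\label{sphere}
r^2\sigma(r)\leq\frac4{p!\,(p+2)}\Bigl(r^2+\frac{p(5-p)}{12}\Bigr)_+^{1+p/2}.
\end{equation}
This is a shifted Berezin bound on the sphere of the kind obtained in~\cite{BLPS}, and we include a proof. We may assume $r>c_0$. Let $L$ be the largest degree with $c_L<r$, and put $x=L+p/2$. The standard summation formulas for spherical harmonics, which are checked by induction on $L$, read
\begin{equation}\label{sums}
M:=\sum_{l\leq L}m_l=\frac{2x}{p!}\prod_{j=1}^{p-1}\Bigl(x+j-\frac p2\Bigr),\qquad
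\sum_{l\leq L}m_lc_l^2=\frac p{p+2}(x^2-1)M.
\end{equation}
By the inequality of arithmetic and geometric means,
\[
\Bigl(\frac{p!\,M}2\Bigr)^2=x^2\prod_{j=1}^{p-1}\Bigl(x^2-\bigl(j-\tfrac p2\bigr)^2\Bigr)\leq t^{2p},
\qquad t^2:=x^2-\frac{(p-1)(p-2)}{12}.
\]
Thus
\[
r^2\sigma(r)=M\Bigl(r^2-\frac{p\,(x^2-1)}{p+2}\Bigr)\leq\frac{2t^p}{p!}\Bigl(r^2+\frac{p(5-p)}{12}-\frac{p\,t^2}{p+2}\Bigr),
\]
and~\eqref{sphere} follows on maximising over $t>0$.

\smallskip
\emph{The case $n\geq6$.} Here $B_0=0$, and by~\eqref{sphere} we may take $f=(\rho^n-r_0^n)/(n+1)!$. By~\eqref{BTY}, the difference $\rho^n/(n+1)!-B(\rho)$ is at least $r_0^n/(n+1)!$ for all $\rho\geq r_0$. By~\eqref{Bf}, it is at least a positive multiple of $\rho^{n-1}$ for large $\rho$. This proves the lemma in this case.

In the remaining cases we bound $B(\rho)-\rho^n/(n+1)!$ by a polynomial of degree $n-1$ which is strictly negative on $[r_0,\infty)$. This is sufficient.

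\smallskip
\emph{The case $n=5$.} For $r\geq3$, inequality~\eqref{sphere} gives
\[
\sigma(r)\leq\frac{(r^2+1/3)^3}{36r^2}\leq\frac{r^4}{36}+\frac{r^2}{30}.
\]
We take $f=\rho^5/720+\rho^3/360-0.4125$. Then~\eqref{Bf} yields
\[
B(\rho)-\frac{\rho^5}{720}\leq-0.06+\frac{7\rho^3}{2160}-\frac{\rho^4}{1440}.
\]
The right-hand side is largest at $\rho=7/2$, where it is less than $-0.02$.

\smallskip
For $n=3$ and $n=4$ the bound~\eqref{sphere} is too crude. We use instead the identity
\begin{equation}\label{primitive}
\int_0^\rho\sigma\,dr=\sum_{c_l<\rho}m_l\Bigl(\rho-2c_l+\frac{c_l^2}\rho\Bigr).
\end{equation}

\smallskip
\emph{The case $n=4$.} With $\nu=l+1$ we have $m_l=\nu^2$ and $c_l^2=\nu^2-\frac14$, and so
\[
2(\nu-c_l)=\frac1{4\nu}+\frac1{16\nu(\nu+c_l)^2}\leq\frac1{4\nu}+\frac1{50\nu^3}.
\]
Let $\rho\geq5/2$, let $x$ be the number of terms in~\eqref{primitive}, and put $t=\rho-x$. Then $-0.05<t<1$, and
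\[
\int_0^\rho\sigma\,dr\leq\frac1\rho\sum_{\nu=1}^x\nu^2(\rho-\nu)^2+\frac1{4\rho}\sum_{\nu=1}^x\nu(\rho-\nu)+\frac x{50}.
\]
In this range of $t$, the Bernoulli polynomials $\mathsf b_3$ and $\mathsf b_5$ satisfy $|\mathsf b_3(t)|\leq0.0482$ and $|\mathsf b_5(t)|\leq0.025$. Summing the powers, we obtain
\begin{align*}
\sum_{\nu=1}^x\nu^2(\rho-\nu)^2&=\frac{\rho^5-\rho}{30}-\frac{\rho^2\mathsf b_3(t)}3+\frac{\rho\,t^2(1-t)^2}2-\frac{\mathsf b_5(t)}5
\leq\frac{\rho^5}{30}+0.017\rho^2,\\
\sum_{\nu=1}^x\nu(\rho-\nu)&=\frac{\rho^3-\rho}6+\frac{\rho\,t(1-t)}2+\frac{\mathsf b_3(t)}3\leq\frac{\rho^3}6.
\end{align*}
Since $x\leq1.02\rho$, it follows that
\[
\int_0^\rho\sigma\,dr\leq\frac{\rho^4}{30}+\frac{\rho^2}{24}+\frac\rho{25}.
\]
By~\eqref{primitive}, $\int_0^{5/2}\sigma\,dr=\frac{94}5-\sqrt3-4\sqrt{15}>1.576$. We may thus take
\[
f=\frac{\rho^4}{120}+\frac{\rho^2}{96}+\frac\rho{100}-0.394.
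\]
For $\rho\geq5/2$, inequality~\eqref{Bf} gives
\[
B(\rho)-\frac{\rho^4}{120}\leq-0.054+0.008\rho+0.0121\rho^2-\frac{\rho^3}{300}
\leq-0.054+0.0153\rho^2-\frac{\rho^3}{300}.
\]
The last expression is largest at $\rho=3.06$, where it is less than $-0.006$.

\smallskip
\emph{The case $n=3$.} With $\nu=l+\frac12$ we have $m_l=2\nu$ and $c_l^2=l(l+1)=\nu^2-\frac14$. Then $(2\nu^2-\frac14)^2-(m_lc_l)^2=\frac1{16}$, and both $2\nu^2-\frac14$ and $m_lc_l$ are at least $2l(l+1)$. Hence
\[
m_lc_l\geq2\nu^2-\frac14-\frac1{64\,l(l+1)},\qquad l\geq1.
\]
Let $\rho\geq2$, let $x$ be the number of terms in~\eqref{primitive}, and put $t=\rho-x$. Then $-0.56<t<0.5$. Summing over $1\leq l\leq x-1$, we get
\[
\sum_{c_l<\rho}m_lc_l\geq\frac{2x^3}3-\frac{5x}{12}-\frac{17}{64}.
\]
Together with~\eqref{sums} and~\eqref{primitive}, this gives
\begin{align*}
\int_0^\rho\sigma\,dr&\leq x^2\rho-\frac{4x^3}3+\frac{5x}6+\frac{17}{32}+\frac{x^2(x^2-1)}{2\rho}\\
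&=\frac{\rho^3}6+\frac\rho3+\frac{17}{32}+\frac{t-4t^3}6-\frac{t^2(1-t^2)}{2\rho}
\leq\frac{\rho^3}6+\frac\rho3+0.565,
\end{align*}
since $(t-4t^3)/6<0.033$ in the given range. As $\int_0^2\sigma\,dr=11-6\sqrt2>2.514$, we may take $f=\rho^3/24+\rho/12-0.487$. Then~\eqref{Bf} yields
\[
B(\rho)-\frac{\rho^3}{24}\leq\frac9{32}+\frac9{160}-0.487-\frac1{120}+\frac{7\rho-\rho^2}{80}
\leq-0.157+\frac{7\rho-\rho^2}{80}.
\]
The last fraction is at most $49/320<0.154$. This completes the proof of Lemma~\ref{ray}.\qed

\begin{remark}
The constant $L_{1/2,n}$ is optimal for every $\Omega$, by Weyl's law. For a fixed bounded domain, the remainder in Theorem~\ref{main} is of order $\lambda^{n/2}$, which is the order of the boundary term in the asymptotics of the Riesz mean.
\end{remark}

\begin{remark}
Every convex domain is star-shaped after a translation. The critical Dirichlet exponent of~\cite{FL1,FL2} is therefore at most $1/2$ in all dimensions $n\geq3$.
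\end{remark}

\section{Cylinders and other examples}\label{examples}

\subsection{Solid cylinders}
We can now remove the thinness condition of~\cite{FS} for star-shaped bases, together with the assumption on the billiard flow.

\begin{thm}\label{cyl}
Let $\Omega\subset\R^n$, $n\geq3$, be a star-shaped open set of finite measure. For every $\ell>0$ and every $k\geq1$, the Dirichlet eigenvalues of $\cdr=\Omega\times(0,\ell)$ satisfy
\[
\lambda_k(\cdr)>4\pi^2\left(\frac k{\omega_{n+1}\,\ell\,|\Omega|}\right)^{2/(n+1)}.
\]
\end{thm}

\begin{proof}
Separation of variables and Theorem~\ref{main} give
\begin{equation}\label{count}
\cN_{\cdr}(\lambda)=\sum_j\left\lfloor\frac\ell\pi\bigl(\lambda-\lambda_j(\Omega)\bigr)_+^{1/2}\right\rfloor
<\frac\ell\pi L_{1/2,n}|\Omega|\,\lambda^{(n+1)/2}.
\end{equation}
Since $L_{1/2,n}/\pi=L_{0,n+1}=\omega_{n+1}/(2\pi)^{n+1}$, it suffices to take $\lambda=\lambda_k(\cdr)$.
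\end{proof}

\begin{remark}
Dividing the identity in~\eqref{count} by $\ell$ and letting $\ell\to\infty$ shows that~\eqref{half} is also necessary for all cylinders over $\Omega$ to satisfy the conjecture. For $n=2$, a bounded domain which is star-shaped about one of its points is simply connected. It thus satisfies~\eqref{polya} by~\cite{TW}, and hence also~\eqref{half}.
\end{remark}

\subsection{Bases lying under a graph}
The basic lemma also applies when the rays are parallel. Let $n\geq2$, and let $\Omega$ be an open set of finite measure of the form
\[
\Omega=\{(r,x')\in\R\times\R^{n-1}:\ 0<r<\rho(x')\},\qquad\rho\geq0.
\]
The set $\{\rho>0\}$ may be any open subset of $\R^{n-1}$, so that $\Omega$ need not be simply connected. We claim that~\eqref{half} holds, so that all cylinders over $\Omega$ satisfy P\'{o}lya's conjecture.

Take $\lambda=1$, and let $W=(1+\Delta_{x'})_+$ on $L^2(\R^{n-1})$. The kernel of $W$ is real and bounded in modulus by $L_{1,n-1}$. Every $u\in C_c^\infty(\Omega)$ vanishes at $r=0$ and satisfies
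\[
\int_\Omega\bigl(|\nabla u|^2+(y^2-1)|u|^2\bigr)dx\geq\int_0^\infty\bigl(\|u'\|^2+y^2\|u\|^2-\langle u,Wu\rangle\bigr)dr.
\]
We average over small cubes $S_\alpha\subset\R^{n-1}$ with $(0,\rho_\alpha)\times S_\alpha\subset\Omega$, as in the proof of Theorem~\ref{main}. We then apply Lemma~\ref{basic} with $r_0=0$, $\Theta=0$ and $A$ equal to the compression of $W$, which is constant. This bounds the Riesz mean by $\frac14L_{1,n-1}|\Omega|=L_{1/2,n}|\Omega|$, as claimed.

\subsection{Domains which tile an infinite cylinder}
Let $\Omega$ satisfy~\eqref{half}. Suppose that non-overlapping isometric copies of a bounded domain $\mathcal D\subset\R^{n+1}$ are contained in $\Omega\times\R$ and fill it up to a null set. Then $\mathcal D$ satisfies P\'{o}lya's conjecture, by P\'{o}lya's own argument~\cite{P}. Indeed, at least $\ell|\Omega|/|\mathcal D|$ copies meet $\cdr$, and they all lie in a cylinder of height $\ell+2\operatorname{diam}\mathcal D$. Dirichlet bracketing gives
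\[
\frac{\ell\,|\Omega|}{|\mathcal D|}\,\cN_{\mathcal D}(\lambda)\leq L_{0,n+1}\,(\ell+2\operatorname{diam}\mathcal D)\,|\Omega|\,\lambda^{(n+1)/2},
\]
and we let $\ell\to\infty$.

This provides many examples which are not products. If $\Omega$ is bounded and star-shaped, we may take
\[
\mathcal D=\{(x,t):\ x\in\Omega,\ \varphi(x)<t<\varphi(x)+\ell\}
\]
for any bounded continuous function $\varphi$. If in addition $\Omega=-\Omega$, we may take the part of $\Omega\times\R$ between the graphs of any two affine functions which do not meet over $\Omega$. In this case the tiling is generated by the point reflections in the centres of the two end faces.

\end{document}
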